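\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ex}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\SL}{\operatorname{SL}(2,\R)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\title[A spectral criterion for the Kontsevich--Zorich cocycle]{A spectral criterion for non-uniform hyperbolicity\\ and a signature formula\\ for the Kontsevich--Zorich exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We recover the Kontsevich--Zorich spectrum of the orbit closure of any translation surface from one bounded operator on that surface, the Poincar\'e operator $\Delta^{-1}\partial_y^2$. The multiplicity of its absolutely continuous spectrum is the number of zero exponents, so the cocycle is non-uniformly hyperbolic if and only if the spectrum is singular. Each exponent $\lambda_j$, $j\geq2$, appears as a growth rate $t^{1-\lambda_j}$ for the energy of forced waves, and the smallest exponent gives the generic rate. We also express individual exponents as averages of a signature, for measures that need only be invariant under the Teichm\"uller flow. As an application, at almost every frequency a tide over a periodic rectangular ridge generates internal waves of energy $t^{1/3+o(1)}$.
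\end{abstract}

\maketitle

\section{Introduction}

Forni's criterion \cite{F3} deduces the non-uniform hyperbolicity of the Kontsevich--Zorich cocycle from the existence of a cylinder decomposition whose waist curves span a Lagrangian subspace. As pointed out in that paper, the condition is not necessary. Filip \cite{Fi2} later determined the number of zero exponents in terms of the monodromy over the whole orbit closure. Much less is understood about the exponents that do not vanish. Their sum is given by the formulas of \cite{Ko}, \cite{F2}, \cite{EKZ}, and their partial sums are bounded below by degrees of holomorphic subbundles \cite{EKMZ}, \cite{DD}. On the surface itself they govern the deviation of ergodic averages \cite{Zo}, \cite{F2}, where the smallest exponent affects only the last term of the expansion.

This paper gives a criterion that is necessary and sufficient and involves a single surface. It also exhibits a linear evolution on the surface whose \emph{leading} behavior is governed by the smallest exponent, and it gives a topological formula for each exponent. All three results come from continuing the Hodge norm to complex values of the Teichm\"uller time.

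\smallskip
Let $(X,\omega)$ be a translation surface of genus $g\geq2$ and area one, and write $\omega=dx+i\,dy$. By \cite{EM}, \cite{EMM} its $\SL$-orbit closure is the support of a unique ergodic $\SL$-invariant probability measure. We denote the non-negative Kontsevich--Zorich exponents of this measure by
$$1=\lambda_1>\lambda_2\geq\dots\geq\lambda_g\geq0$$
(the strict inequality is proved in \cite{F2}), and we set $z=\#\{j:\lambda_j=0\}$. The cocycle has $2z$ zero exponents, and it is \emph{non-uniformly hyperbolic} when $z=0$.

Let $(\cdot,\cdot)$ be the Hermitian product on square-integrable complex $1$-forms, and let $\Ex=\{du: u\in W^{1,2}(X)\}$ be the closed subspace of exact forms. Let $\Pi$ be the orthogonal projection onto $\Ex$, and set $R(a\,dx+b\,dy)=b\,dy$.

\begin{definition}
The \emph{Poincar\'e operator} of $(X,\omega)$ is the self-adjoint operator $P=\Pi R|_{\Ex}$. It satisfies $0\leq P\leq1$, and on functions it is $\Delta^{-1}\partial_y^2$.
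\end{definition}

For $\tau$ in the upper half-plane $\HH$, let $X_\tau$ be the Riemann surface on which $\zeta_\tau=dx+\tau\,dy$ is holomorphic. These surfaces form the Teichm\"uller disk of $\omega$. We write $E(\tau)=H^{1,0}(X_\tau)\subset H^1(X,\C)$.

\begin{theorem}\label{thm:criterion}
For every translation surface, the absolutely continuous part of $P$ is unitarily equivalent to multiplication by $s$ on $L^2([0,1],ds;\C^{2z})$. The following are equivalent:
\begin{enumerate}
\item the Kontsevich--Zorich cocycle over the orbit closure is non-uniformly hyperbolic;
\item the spectrum of $P$ is purely singular;
\item $E(\tau)\cap E(i)=\{0\}$ for some $\tau\in\HH$.
\end{enumerate}
\end{theorem}

The positive exponents are visible in the fine structure of the spectrum. For a class $c\in H^1(X,\C)$ let $\gamma_c$ be its harmonic representative, let $\phi_c=\Pi R\gamma_c$, and let $\sigma_c$ be the spectral measure of $\phi_c$ for $P$. For real $c$ and $\nu\in(0,1)$ consider the problem
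\begin{equation}\label{eq:wave}
e''+Pe=-\phi_c\cos\nu t,\qquad e(0)=e'(0)=0,
\end{equation}
with energy $\mathsf E_c(t)=(e',e')+(Pe,e)$. Equation \eqref{eq:wave} says that the closed form $\gamma_c\cos\nu t+e(t)$ is locally the differential of a solution of the equation of internal waves, $\partial_t^2\Delta\psi+\partial_y^2\psi=0$. The waves are thus driven by prescribed oscillating fluxes, as they are by a tide.

\begin{theorem}\label{thm:energy}
For every translation surface and almost every $\nu\in(0,1)$ there is a function $\lambda:H^1(X,\R)\setminus\{0\}\to\{\lambda_1,\dots,\lambda_g\}$ with the following properties.
\begin{enumerate}
\item For each $\ell$, the set $\{\lambda\geq\ell\}\cup\{0\}$ is a subspace of dimension $2\,\#\{j:\lambda_j\geq\ell\}$. For $\ell=1$ it is spanned by $[dx]$ and $[dy]$.
\item If $\lambda(c)<1$, then, as $\eta\to0$ and $t\to+\infty$,
$$\sigma_c([\nu^2-\eta,\nu^2+\eta])=\eta^{1+\lambda(c)+o(1)},\qquad \mathsf E_c(t)=t^{1-\lambda(c)+o(1)}.$$
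\end{enumerate}
In particular $\mathsf E_c(t)=t^{1-\lambda_g+o(1)}$ for all $c$ outside a proper subspace.
\end{theorem}

We turn to the formula for the exponents. Let $\|\cdot\|_\tau$ be the Hodge norm of $X_\tau$, let $\langle c,c'\rangle=\int_X c\wedge c'$, and for $\theta\in\R$ set
$$L(\theta)=\{c\in H^1(X,\R):\|c\|_{\theta+i\eta}\to0\text{ as }\eta\to0\}.$$
If $z=0$, then $L(\theta)$ is Lagrangian for almost every $\theta$. It is Poincar\'e dual to Zorich's asymptotic Lagrangian of the foliation $\{dx+\theta\,dy=0\}$ \cite{Zo}.

\begin{definition}
Suppose that the spaces $L(1)$ and $L(-1)$ of the two diagonal foliations of $\omega$ are transverse Lagrangians. The \emph{Maslov form} of $\omega$ is the quadratic form on $H^1(X,\R)$ given by
$$Q_\omega(c)=\langle c_+,c_-\rangle,\qquad c=c_++c_-,\quad c_\pm\in L(\pm1).$$
\end{definition}

We write $\sig$ for the number of positive squares of a form minus the number of negative ones, and $g_t=\operatorname{diag}(e^t,e^{-t})$ for the Teichm\"uller flow.

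\begin{theorem}\label{thm:signature}
Let $\mu$ be an ergodic $g_t$-invariant probability measure on a stratum, and assume that $z=0$ for $\mu$-almost every surface. Then $Q_\omega$ is defined almost everywhere, and the sum of the $\mu$-exponents on any measurable $g_t$-invariant subbundle $V$ of the real Hodge bundle equals
$$\int\sig\big(Q_\omega|_{V(\omega)}\big)\,d\mu(\omega).$$
In particular, if the exponent $\lambda_j^\mu$ is simple, with Oseledets line $V_j$, then
$$\frac{1+\lambda_j^\mu}{2}=\mu\{\omega: Q_\omega\text{ is positive on }V_j(\omega)\}.$$
\end{theorem}

The hypothesis concerns $\SL$-orbit closures, and $\mu$ itself may have zero exponents. It holds for every $\mu$ in genus two \cite{Ba}. Unlike the partial sum formulas of \cite{F2}, \cite{F3}, this one needs no $\SL$-invariance, and its integrand is an integer in which the Hodge metric does not appear. It does still involve the Oseledets subspaces. We obtain no closed-form values for individual exponents, and we do not determine the behavior of $\lambda_g$ in large genus.

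\smallskip
Several ideas used below come from elsewhere. Theorem~\ref{thm:criterion} is an analogue of the theorem of Kotani and Simon \cite{KS} for ergodic Jacobi matrices on a strip. Forni \cite{F1} already applied Fatou's theorem to resolvents built from the Cauchy--Riemann operators of a translation surface. The continuation of an energy in a material parameter is the method of Bergman, Milton and Golden--Papanicolaou \cite{GP}. The proof of Theorem~\ref{thm:signature} uses the exponential representation of Aronszajn and Donoghue \cite{AD}; for a Lagrangian $V$ and an $\SL$-invariant $\mu$, the result is akin to the expression of Toledo invariants by Maslov indices \cite{BIW}. We rely on the genericity theorems of Chaika and Eskin \cite{CE}. The lower bound on the multiplicity in Theorem~\ref{thm:criterion} rests on Filip's theorem \cite{Fi2}, of which the equivalence of (1) and (3) is a short consequence.

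On planar domains the operator $P$ has a long history (see \cite{Ra}, \cite{DWZ}). Recent work treats ray dynamics with attractors, where the spectrum is absolutely continuous \cite{CS}, \cite{DWZ}, and ray dynamics with a Diophantine rotation number, where the energy stays bounded \cite{CL}. Theorem~\ref{thm:energy} describes a regime between these two.

\smallskip
Section~\ref{sec:formulas} continues the Hodge norm to complex time and relates it to the resolvent of $P$. Section~\ref{sec:boundary} studies its boundary values. Theorems~\ref{thm:energy} and~\ref{thm:signature} are proved in Section~\ref{sec:asymptotic}, and Theorem~\ref{thm:criterion} in Section~\ref{sec:nuh}. Section~\ref{sec:applications} contains applications.

\section{Formulas for the Hodge norm}\label{sec:formulas}

Throughout, $\tau=\theta+i\eta\in\HH$, and functions are integrated against $dx\wedge dy$. The $L^2$ norm of $\alpha=a\,dx+b\,dy$ on $X_\tau$ is given by
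\begin{equation}\label{eq:norm}
\|\alpha\|_\tau^2=\int\big(\eta|a|^2+\eta^{-1}|b-\theta a|^2\big).
\end{equation}
These norms are equivalent to each other, so the spaces of closed and of exact $L^2$ forms do not depend on $\tau$. A form $\alpha$ is closed if and only if $\int\alpha\wedge\beta=0$ for all $\beta\in\Ex$. The Hodge norm of a class is the least norm of a representative, and we abbreviate $|c|=\|c\|_i$.

We identify $E(\tau)$ with the space of closed $L^2$ forms $h\zeta_\tau$. The same description defines $E(-\tau)$, which is the complex conjugate of $E(-\bar\tau)$.

Define $J_\tau(a\,dx+b\,dy)=\tau^{-1}b\,dx+\tau a\,dy$, so that $J_\tau\zeta_{\pm\tau}=\pm\zeta_{\pm\tau}$. Consider the symmetric bilinear form
$$G_\tau(\alpha,\alpha')=i\int J_\tau\alpha\wedge\alpha'=\int\big(-i\tau\,aa'+i\tau^{-1}bb'\big).$$
Every form can be written uniquely as $\alpha=\alpha_++\alpha_-$ with $\alpha_\pm=h_\pm\zeta_{\pm\tau}$. Since $a=h_++h_-$ and $b=\tau(h_+-h_-)$,
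\begin{equation}\label{eq:coercive}
[\alpha]_\tau^2:=\re G_\tau(\alpha,\bar\alpha)=\eta\int\big(|a|^2+|\tau|^{-2}|b|^2\big)=\|\alpha_+\|_\tau^2+\|\alpha_-\|_{-\bar\tau}^2.
\end{equation}
By the Lax--Milgram lemma, each class $c$ has a unique representative $\alpha_c(\tau)$ with $G_\tau(\alpha_c(\tau),\Ex)=0$, and it depends holomorphically on $\tau$. We set $G_\tau(c,c')=G_\tau(\alpha_c(\tau),\alpha_{c'}(\tau))$.

\begin{lemma}\label{lem:G}
The forms $\alpha_c(\tau)$ fill the space $E(\tau)\oplus E(-\tau)$. If $c=c_++c_-$ is the corresponding decomposition of a class, then
\begin{equation}\label{eq:G}
G_\tau(c,c')=i\langle c_+-c_-,c'\rangle,\qquad \re G_\tau(c,\bar c)=\|c_+\|_\tau^2+\|c_-\|^2_{-\bar\tau}.
\end{equation}
For $\tau=ie^{-2t}$, the restriction of $G_\tau$ to real classes is the Hodge inner product of $g_t\omega$.
\end{lemma}

\begin{proof}
The condition $G_\tau(\alpha,\Ex)=0$ says that $J_\tau\alpha=\alpha_+-\alpha_-$ is closed. For closed $\alpha$, this means that both $\alpha_+$ and $\alpha_-$ are closed. The same condition shows that $G_\tau(c,c')=G_\tau(\alpha_c,\beta)$ for any representative $\beta$ of $c'$. This gives the first formula, and the second follows from \eqref{eq:coercive} on taking $\beta=\bar\alpha_c$. For $\tau=i\eta$, the form $G_\tau(\alpha,\bar\alpha)$ coincides with \eqref{eq:norm}.
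\end{proof}

Thus, in a real basis, $G_\tau$ is a holomorphic family of symmetric matrices with positive definite real part.

For $\theta>0$ put $s(\tau)=\tau^2/(1+\tau^2)$, which lies in $\HH$. Comparing coefficients gives
\begin{equation}\label{eq:pencil}
\big((R-s(\tau))\alpha,\beta\big)=\frac{-i\tau}{1+\tau^2}\,G_\tau(\alpha,\bar\beta).
\end{equation}
Since $\gamma_c\perp\Ex$, it follows that
\begin{equation}\label{eq:resolvent}
\alpha_c(\tau)=\gamma_c-(P-s(\tau))^{-1}\phi_c.
\end{equation}
The map $\theta\mapsto s(\theta)$ is a diffeomorphism of $(0,\infty)$ onto $(0,1)$. Fix $\theta>0$. For $\phi\in\Ex$ with spectral measure $\sigma_\phi$, let
$$m_\phi(\eta)=\int\frac{\eta\,d\sigma_\phi(u)}{(u-s(\theta))^2+\eta^2}.$$
Below, $\asymp$ denotes comparability for small $\eta$, with constants that depend only on the surface and on $\theta$.

\begin{lemma}\label{lem:poisson}
For $\phi\in\Ex$ and $c\in H^1(X,\C)$,
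$$m_\phi(\eta)\asymp\big[(P-s(\tau))^{-1}\phi\big]_\tau^2,\qquad m_{\phi_c}(\eta)+\eta|c|^2\asymp\re G_\tau(c,\bar c).$$
\end{lemma}

\begin{proof}
We have $s(\tau)=s(\theta)+i\eta s'(\theta)+O(\eta^2)$ with $s'(\theta)>0$. Hence $|u-s(\tau)|^2\asymp(u-s(\theta))^2+\eta^2$ for real $u$. By \eqref{eq:coercive}, $[\alpha]_\tau^2\asymp\eta\,(\alpha,\alpha)$. The first estimate now follows from the spectral theorem. The second follows in the same way, because the two terms of \eqref{eq:resolvent} are orthogonal.
\end{proof}

\section{Boundary values}\label{sec:boundary}

Let $e^{\pm d_j(\tau)}$, with $d_1\geq\dots\geq d_g\geq0$, be the singular values of the identity map of $H^1(X,\R)$ from the norm $|\cdot|$ to the norm $\|\cdot\|_\tau$.

\begin{lemma}\label{lem:cartan}
The Hermitian form $\|f\|_\tau^2$ on $E(\tau)$ has eigenvalues $1/\cosh2d_j(\tau)$ with respect to $|f|^2$. Moreover,
$$\dim E(\tau)\cap E(i)=\#\{j:d_j(\tau)=0\}.$$
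\end{lemma}

\begin{proof}
By the Cartan decomposition of the symplectic group, $H^1(X,\R)$ is a sum of $g$ planes which are orthogonal for both norms and stable under both Hodge star operators. The $j$-th plane has a $|\cdot|$-orthonormal basis $p,q$ with $\|p\|_\tau=e^{-d_j}$ and $\|q\|_\tau=e^{d_j}$. In its complexification, $E(i)$ is spanned by $p+iq$ and $E(\tau)$ by $f=e^{d_j}p+ie^{-d_j}q$. Finally, $\|f\|_\tau^2=2$ and $|f|^2=2\cosh 2d_j$.
\end{proof}

Let $\omega_\tau=\eta^{-1/2}\zeta_\tau$, a differential of area one. The curve $t\mapsto\omega_{\theta+ie^{-2t}}$ is the $g_t$-orbit of the image of $\omega$ under $\left(\begin{smallmatrix}1&\theta\\0&1\end{smallmatrix}\right)$. Write this matrix as $br$, with $b$ lower triangular and $r$ a rotation. Since $g_tbg_{-t}$ is bounded for $t\geq0$, the curve differs from $g_tr\omega$ by bounded elements of $\SL$.

Chaika and Eskin \cite[Theorems 1.1 and 1.2]{CE} prove that, for every $\omega$ and almost every $r$, the orbit $g_tr\omega$ satisfies the conclusions of the Birkhoff and Oseledets theorems for the measure on the orbit closure. Hence there is a compact subset $\mathcal C$ of the stratum such that, for almost every $\theta\in\R$:
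\begin{itemize}
\item[(B)] the set of times $t$ with $\omega_{\theta+ie^{-2t}}\in\mathcal C$ has lower density greater than $1/2$;
\item[(O)] $d_j(\theta+ie^{-2t})/t\to\lambda_j$ for all $j$, and the classes whose norm decays exponentially along this ray form a space of dimension $g-z$.
\end{itemize}

We also use two facts about the identity component $\mathbf G$ of the real Zariski closure of the monodromy on $H^1(X,\R)$ over the orbit closure.
\begin{itemize}
\item[(F)] The zero weight space of a maximal $\R$-split torus of $\mathbf G$ has dimension $2z$ \cite[Theorem 1.1]{Fi2}.
\item[(H)] The group $\mathbf G$ is semisimple, and conjugation by the Hodge star operator is a Cartan involution of it. The Hodge structures at any two points of the universal cover of the orbit closure are conjugate under $\mathbf G$.
\end{itemize}
Statement (H) holds for polarized variations of Hodge structure over algebraic varieties, by the normality of the monodromy group and the theorem of the fixed part (see \cite{An} and \cite[\S3]{Mo}). Orbit closures are algebraic, once the area normalization is dropped, by \cite{Fi1}.

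\begin{lemma}\label{lem:common}
We have $\min_{\tau\in\HH}\dim E(\tau)\cap E(i)=z$.
\end{lemma}

\begin{proof}
By (H) and the Cartan decomposition of $\mathbf G$, we have $E(\tau)=\exp(A)E(i)$, where $A$ belongs to the Lie algebra of $\mathbf G$, is symmetric, and anticommutes with the star operator of $X_i$. Such an $A$ is tangent to a split torus, so $\dim\ker A\geq2z$ by (F). The space $\ker A$ is stable under the star operator, and its $(1,0)$-part lies in $E(\tau)\cap E(i)$. This proves the lower bound. By (O), $d_{g-z}(\tau)>0$ for some $\tau$, and Lemma~\ref{lem:cartan} gives the upper bound.
\end{proof}

By Fatou's theorem and polarization, $G_\tau$ has a finite non-tangential limit $G_\theta$ at almost every real $\theta$. We call $\theta>0$ \emph{regular} if this limit exists, (B) and (O) hold for both $\theta$ and $-\theta$, and the flows of $\partial_y\mp\theta\partial_x$ on $X$ are ergodic. By the above and by \cite{KMS}, almost every $\theta>0$ is regular.

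\begin{lemma}\label{lem:eigenvalues}
Let $\theta$ be regular.
\begin{enumerate}
\item As $\eta\to0$, the eigenvalues of $\re G_{\theta+i\eta}$ are $\eta^{\lambda_j+o(1)}$, where each index $j=1,\dots,g$ is taken twice.
\item The rank of $\re G_\theta$ is $2z$.
\item If $z=0$, then $L(\theta)$ and $L(-\theta)$ are transverse Lagrangians, and $G_\theta(c,c)=2i\langle c_+,c_-\rangle$ whenever $c=c_++c_-$ with $c_\pm\in L(\pm\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the first formula in \eqref{eq:G}, the projections onto $E(\pm\tau)$ converge as $\eta\to0$. In particular $|c_+|^2+|c_-|^2\asymp|c|^2$. By the second formula, Lemma~\ref{lem:cartan} and the min-max principle, the eigenvalues of $\re G_\tau$ are comparable to the $2g$ numbers
$$\frac1{\cosh2d_j(\theta+i\eta)},\qquad\frac1{\cosh2d_j(-\theta+i\eta)}.$$
Now (1) follows from (O). These numbers tend to $0$ for $j\leq g-z$. For $j>g-z$ they are identically $1$, by Lemmas~\ref{lem:cartan} and~\ref{lem:common}. This proves (2).

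Let $E_\pm$ be the ranges of the limit projections. They are complementary complex Lagrangians, and they are the limits of $E(\pm\tau)$. For $c\in L(\theta)$ and $f\in E(\tau)$, Lemma~\ref{lem:cartan} gives
$$|\langle c,f\rangle|\leq\|c\|_\tau\|f\|_\tau\leq\|c\|_\tau|f|.$$
So $c$ annihilates $E_+$, and therefore belongs to it. If $z=0$, then $\dim L(\theta)\geq g$ by (O), hence $E_+=L(\theta)\otimes\C$. The same argument at $-\theta$, followed by complex conjugation, gives $E_-=L(-\theta)\otimes\C$. Statement (3) is then the limit of \eqref{eq:G}.
\end{proof}

\section{Asymptotic formulas}\label{sec:asymptotic}

We first pass from Poisson integrals to masses of intervals.

\begin{lemma}\label{lem:dimension}
Let $I_\eta=[s(\theta)-\eta,s(\theta)+\eta]$. If $m_\phi(\eta)=\eta^{\lambda+o(1)}$ with $0\leq\lambda<1$, then $\sigma_\phi(I_\eta)=\eta^{1+\lambda+o(1)}$.
\end{lemma}

\begin{proof}
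The upper bound follows from $\sigma_\phi(I_\eta)\leq2\eta\,m_\phi(\eta)$. For the lower bound, split the integral defining $m_\phi(\eta)$ at the endpoints of $I_\rho$:
$$m_\phi(\eta)\leq\frac{\sigma_\phi(I_\rho)}{\eta}+\frac{2\eta}{\rho}\,m_\phi(\rho).$$
Fix $\delta>0$ and take $\eta=\rho^{1+\delta}$. The left side is $\rho^{\lambda+\lambda\delta+o(1)}$. The last term is $\rho^{\lambda+\delta+o(1)}$, which is negligible because $\lambda<1$. Hence $\sigma_\phi(I_\rho)\geq\rho^{(1+\lambda)(1+\delta)+o(1)}$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Let $\nu^2=s(\theta)$ with $\theta$ regular, and let $A_n$ be the positive square root of $\re G_{\theta+ie^{-n}}$. For each real $c\neq0$, the function $\re G_\tau(c,c)$ is positive and harmonic. By Harnack's inequality it changes by a factor of at most $e$ when $\eta$ does. So the matrices $A_{n+1}A_n^{-1}$ and their inverses are bounded. By Lemma~\ref{lem:eigenvalues}(1), the singular values of $A_n$ have exponential rates $-\lambda_j/2$.

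For a product of bounded matrices whose singular values have exponential rates, every vector has one of these rates, and the rates define a filtration with the corresponding multiplicities \cite[Proposition 1.3]{Ru}. We obtain a function $\lambda$ with the stated dimensions such that
$$\re G_{\theta+i\eta}(c,c)=\eta^{\lambda(c)+o(1)}.$$
On the span of $[dx]$ and $[dy]$ we have $\phi_c=0$, so $\lambda(c)=1$ by Lemma~\ref{lem:poisson}. As $\lambda_2<1$, this proves (1).

If $\lambda(c)<1$, then $m_{\phi_c}(\eta)=\eta^{\lambda(c)+o(1)}$ by Lemma~\ref{lem:poisson}, and Lemma~\ref{lem:dimension} gives the estimate for $\sigma_c$. By Duhamel's formula,
$$\mathsf E_c(t)=\int|D_t(u)|^2\,d\sigma_c(u),\qquad D_t(u)=\int_0^te^{-ir\sqrt u}\cos\nu r\,dr.$$
Uniformly in $u\in[0,1]$ we have $D_t(u)=\frac12\int_0^te^{ir(\nu-\sqrt u)}dr+O(1)$. So, for large $t$, $|D_t(u)|\leq C\min(t,|u-\nu^2|^{-1})$ everywhere and $|D_t(u)|\geq t/4$ on $I_{\nu/t}$. Therefore
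$$\frac{t^2}{16}\,\sigma_c(I_{\nu/t})\leq\mathsf E_c(t)\leq C'\,t\,m_{\phi_c}(1/t).$$
Both sides are $t^{1-\lambda(c)+o(1)}$.
\end{proof}

Theorem~\ref{thm:signature} follows from an exact identity along a single geodesic.

\begin{lemma}\label{lem:signature}
Suppose that $z=0$. Then $Q_{g_r\omega}$ is defined for almost every $r\in\R$. For every subspace $W\subset H^1(X,\R)$, with basis $c_1,\dots,c_k$, and every $t\in\R$,
\begin{equation}\label{eq:signature}
\frac{d}{dt}\log\|c_1\wedge\dots\wedge c_k\|_{g_t\omega}=\int_\R\frac{\sig(Q_{g_r\omega}|_W)}{\cosh^2 2(t-r)}\,dr.
\end{equation}
\end{lemma}

\begin{proof}
The spaces $L(\pm1)$ of $g_r\omega$ are the spaces $L(\pm e^{-2r})$ of $\omega$. By Lemma~\ref{lem:eigenvalues}(3), for almost every $r$ the form $Q_{g_r\omega}$ is defined and $G_{e^{-2r}}=2iQ_{g_r\omega}$.

For $w=t+iv$ with $|v|<\pi/4$, let $M(w)$ be the matrix of $G_{ie^{-2w}}|_W$ in the given basis. Its eigenvalues $\xi_1,\dots,\xi_k$ have positive real part. Using principal logarithms, put
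$$\Phi(w)=\tfrac12\log\det M(w)=\tfrac12\sum_j\log\xi_j.$$
This function is holomorphic, and $|\im\Phi|\leq k\pi/4$. By Lemma~\ref{lem:G}, for real $t$ it equals $\log\|c_1\wedge\dots\wedge c_k\|_{g_t\omega}$.

Since its imaginary part is bounded, $\Phi$ has finite boundary values almost everywhere. Hence, for almost every $r$, the matrix $M(r+i\pi/4)=2iQ_{g_r\omega}|_W$ is invertible. Its eigenvalues have arguments $\pm\pi/2$, so
$$\im\Phi(r+i\pi/4)=\frac\pi4\,\sig(Q_{g_r\omega}|_W).$$
As $\im\Phi$ vanishes on the real axis, Poisson's formula for the strip $0<v<\pi/4$ reads
$$\im\Phi(t+iv)=\frac12\int_\R\frac{\sin4v}{\cosh4(t-r)+\cos4v}\,\sig(Q_{g_r\omega}|_W)\,dr.$$
Differentiating at $v=0$ and using $\partial_t\re\Phi=\partial_v\im\Phi$ gives \eqref{eq:signature}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signature}]
By Lemma~\ref{lem:signature}, Fubini's theorem and the invariance of $\mu$, the form $Q_\omega$ is defined $\mu$-almost everywhere. Apply \eqref{eq:signature} at $t=0$ with $W=V(\omega)$. The left side is a bounded function of $\omega$. By the theorems of Birkhoff and Oseledets, its integral is the sum of the exponents on $V$. On the right side, $W=V(g_r\omega)$ for every $r$. The formula follows from the invariance of $\mu$, because $\int_\R\cosh^{-2}2r\,dr=1$.

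If $V$ is a line bundle, the proof of Lemma~\ref{lem:signature} shows that $Q_\omega|_{V(\omega)}\neq0$ almost everywhere. The signature is then $\pm1$, which gives the last assertion.
\end{proof}

\section{Non-uniform hyperbolicity}\label{sec:nuh}

Let $\K\subset\Ex$ be the smallest closed $P$-invariant subspace containing all the vectors $\phi_c$, and let $\K^\perp$ be its orthogonal complement in $\Ex$. The previous sections concern only $\K$. The remaining point is that cohomology accounts for all of the absolutely continuous spectrum.

For $F\in L^2(X)$ of mean zero, set
$$N_\tau(F)=\sup\Big\{\Big|\int Fv\Big|: v\in W^{1,2}(X),\ \|dv\|_\tau\leq1\Big\}.$$

\begin{lemma}\label{lem:ergodic}
If $\theta$ is regular, there is a sequence $\eta_n\to0$ such that $N_{\pm\theta+i\eta_n}(F)\to0$ for every such $F$.
\end{lemma}

\begin{proof}
By (B) we can choose $\eta_n\to0$ so that both $\omega_{\theta+i\eta_n}$ and $\omega_{-\theta+i\eta_n}$ lie in $\mathcal C$. The Poincar\'e inequality holds with a uniform constant on $\mathcal C$, and all the $\omega_\tau$ have the same area form.

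Let $v_n$ have mean zero and satisfy $\|dv_n\|_{\theta+i\eta_n}\leq1$. Then $v_n$ is bounded in $L^2(X)$, and $(\partial_y-\theta\partial_x)v_n\to0$ in $L^2(X)$ by \eqref{eq:norm}. Any weak limit of $v_n$ is therefore invariant under the flow of $\partial_y-\theta\partial_x$. It has mean zero, so it vanishes by ergodicity. Hence $\int Fv_n\to0$. The argument for $-\theta$ is the same.
\end{proof}

\begin{lemma}\label{lem:singular}
The restriction of $P$ to $\K^\perp$ has purely singular spectrum.
\end{lemma}

\begin{proof}
For $\phi\in\Ex$ let $e=(P-s(\tau))^{-1}\phi$, and let $\delta_\tau(\phi)$ be the distance from $e$ to the space of forms $E(\tau)\oplus E(-\tau)$ in the norm $[\cdot]_\tau$. This is a seminorm in $\phi$, and $\delta_\tau(\phi)^2\leq C(\theta)\,m_\phi(\eta)$ by Lemma~\ref{lem:poisson}. We estimate it for two classes of vectors.

\smallskip
First let $\phi\in\K^\perp$, so that $e\in\K^\perp$. Both $(e,\alpha)$ and $(Re,\alpha)$ vanish for $\alpha\in\K$. They also vanish for $\alpha=\gamma_c$, because $(Re,\gamma_c)=(e,\phi_c)$. By \eqref{eq:resolvent} they vanish for all $\alpha=\alpha_c(\tau)$. By \eqref{eq:coercive}, the inner product of $[\cdot]_\tau$ is a linear combination of these two pairings. So $e$ is orthogonal to $E(\tau)\oplus E(-\tau)$, and
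\begin{equation}\label{eq:orthogonal}
\delta_\tau(\phi)^2=[e]_\tau^2\asymp m_\phi(\eta)\qquad\text{for }\phi\in\K^\perp.
\end{equation}

Next let $\mathcal D$ be the set of $\phi\in\Ex$ for which there is an $F\in L^2(X)$ of mean zero with $(\phi,dv)=\int F\bar v$ for all $v$. It is dense in $\Ex$, since a function orthogonal to all such $F$ is constant. For $\phi\in\mathcal D$, formula \eqref{eq:pencil} gives
$$\frac{-i\tau}{1+\tau^2}\,G_\tau(e,dv)=\int Fv.$$
Since $e=e_++e_-$ is closed, $G_\tau(e,dv)=\pm2i\int e_\pm\wedge dv$. On $X_\tau$, write the $(1,0)$-form $e_+$ as the orthogonal sum of a holomorphic form and a form $\partial w$, with $w\in W^{1,2}(X)$. Then
$$\|\partial w\|_\tau^2=i\int e_+\wedge d\bar w\leq C(\theta)\,N_\tau(F)\,\|dw\|_\tau,\qquad\|dw\|_\tau=\sqrt2\,\|\partial w\|_\tau.$$
This bounds the distance from $e_+$ to $E(\tau)$. The same argument applies to $\overline{e_-}$ on $X_{-\bar\tau}$. By \eqref{eq:coercive},
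\begin{equation}\label{eq:dense}
\delta_\tau(\phi)\leq C(\theta)\big(N_\tau(F)+N_{-\bar\tau}(F)\big)\qquad\text{for }\phi\in\mathcal D.
\end{equation}

Now let $\phi\in\K^\perp$, and choose $\phi_k\in\mathcal D$ converging to $\phi$. Write $\sigma'$ for the density of the absolutely continuous part of a measure $\sigma$. Almost every $\theta>0$ is regular and satisfies $m_\psi(\eta)\to\pi\sigma_\psi'(s(\theta))$ for $\psi=\phi$ and for all $\psi=\phi-\phi_k$. Along the sequence of Lemma~\ref{lem:ergodic} we have $\delta_\tau(\phi_k)\to0$ by \eqref{eq:dense}. So \eqref{eq:orthogonal} and the triangle inequality give
$$\sigma_\phi'(s(\theta))\leq C(\theta)\,\sigma'_{\phi-\phi_k}(s(\theta))\qquad\text{for all }k.$$
The integral of $\sigma'_{\phi-\phi_k}$ is at most $(\phi-\phi_k,\phi-\phi_k)$, so a subsequence of these densities tends to zero almost everywhere. Hence $\sigma_\phi'=0$ almost everywhere.
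\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemma~\ref{lem:singular} it suffices to consider $P|_\K$. Let $\Sigma$ be the matrix spectral measure of the vectors $\phi_c$, where $c$ runs over a basis of $H^1(X,\R)$. These vectors generate $\K$, so the multiplicity of the absolutely continuous spectrum at almost every $s$ is the rank of the density $\Sigma'(s)$. Letting $\eta\to0$ in Lemma~\ref{lem:poisson} shows that, for almost every $\theta>0$, the non-negative forms $\Sigma'(s(\theta))$ and $\re G_\theta$ are comparable. Their common rank is $2z$ by Lemma~\ref{lem:eigenvalues}(2).

This proves the first assertion and the equivalence of (1) and (2). The equivalence of (1) and (3) is Lemma~\ref{lem:common}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Surfaces with known exponents}

If the orbit closure of $\omega$ is Lagrangian in the sense of \cite{F3}, then $z=0$, so $P$ has purely singular spectrum. If it is a component of a stratum, the exponents are also distinct \cite{AV}, and Theorem~\ref{thm:energy} yields $g-1$ different rates of growth. At the other extreme, the maximally degenerate surfaces of genus $3$ and $4$ recalled in \cite{F3} have absolutely continuous spectrum of multiplicity $4$ and $6$.

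In genus two, every orbit closure has $\lambda_2=1/3$ in $\mathcal H(2)$ and $\lambda_2=1/2$ in $\mathcal H(1,1)$ \cite{Ba}, \cite{EKZ}.

\begin{corollary}
On every translation surface of genus two, $P$ has purely singular spectrum. For almost every $\nu$ and every real class $c$ outside the span of $[dx]$ and $[dy]$, the energy $\mathsf E_c(t)$ is $t^{2/3+o(1)}$ in $\mathcal H(2)$ and $t^{1/2+o(1)}$ in $\mathcal H(1,1)$.
\end{corollary}

\subsection{Tides over a periodic ridge}

Let $0<w<\ell$ and $0<h<H$, and consider the channel
$$\Omega=\big(\R/\ell\Z\times(0,H)\big)\setminus\big([0,w]\times(0,h]\big).$$
Let $\psi_0$ be the harmonic function equal to $0$ on the lower boundary component and to $1$ on the upper one. Let $\psi=\psi_0\cos\nu t+u$ solve $\partial_t^2\Delta\psi+\partial_y^2\psi=0$, with $u(t)\in W_0^{1,2}(\Omega)$ and $u=\partial_tu=0$ at time zero.

\begin{corollary}
For all $w,h,\ell,H$ as above and almost every $\nu\in(0,1)$,
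$$\int_\Omega\big(|\nabla\partial_tu|^2+|\partial_yu|^2\big)=t^{1/3+o(1)}.$$
\end{corollary}

\begin{proof}
Unfold $\Omega$ to a translation surface $X$ made of four copies, and rescale it to area one. It carries two commuting reflections, and both commute with $P$. Odd extension identifies $dW_0^{1,2}(\Omega)$ with the space of exact forms that are odd under both reflections. By Schwarz reflection, $d\psi_0$ extends in the same way to a non-zero harmonic form $\gamma_c$. Thus $du$ extends to the solution of \eqref{eq:wave}, and the integral in the statement is $\mathsf E_c(t)/4$.

The quotient of $X$ by the product of the reflections is the double of $\Omega$. This is a torus with cone angles $3\pi,3\pi,\pi,\pi$, that is, a point of the stratum $\mathcal Q(1^2,-1^2)$. The class $c$ belongs to the plane $H^+$ of classes pulled back from this torus, and $H^+$ is stable under the Hodge star operator of every $X_\tau$. The exponents on $H^+$ are $\pm2/3$ for every orbit closure in that stratum \cite{DHL}, \cite{EKZ}, and they are attained in almost every direction \cite{CE}.

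In \eqref{eq:G}, both $c_+$ and $c_-$ lie in $H^+\otimes\C$, and $|c_+|^2+|c_-|^2\asymp|c|^2$ for regular $\theta$. Lemma~\ref{lem:cartan}, applied in this plane, gives $\re G_{\theta+i\eta}(c,c)=\eta^{2/3+o(1)}$. Hence $\lambda(c)=2/3$, and Theorem~\ref{thm:energy} applies.
\end{proof}

\end{document}
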